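# A third regime of shape fluctuations in first passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first passage percolation on $\mathbf Z^2$ when the least passage time of an edge is $1$, and this value is an isolated atom whose mass is the critical probability of oriented percolation. We prove that the passage time from $(0,0)$ to $(n,n)$ has variance of order $\log n$ and obeys a central limit theorem. Optimal paths nevertheless wander by at least $n^{1/2+\varepsilon}$, so the relation $\chi=2\xi-1$ fails. The asymptotic shape has no flat edge in this direction, but its curvature vanishes there. The geometric results rest on a new theorem about critical oriented percolation: its width at height $n$ is at least $n^{1/2+\varepsilon}$, which improves the known bound $n^{2/5}$. For a supercritical atom, we show that the variance is bounded on the whole closed percolation cone.

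## 1. Introduction of the model and results

Give the edges of $\mathbf Z^2$ independent passage times $t(e)\ge0$ with a common distribution $F$. Let $T(u,v)$ be the least total time of a path from $u$ to $v$, and call a path attaining it *optimal*. We always assume that $t(e)$ is nonconstant and that
$$Ee^{\lambda t(e)}<\infty\quad\text{for some }\lambda>0. \tag{1.1}$$
If $F(0)<p_c=1/2$, then $T(0,nu)/n$ converges to a norm $\mu(u)$. Its unit ball $\mathbf B$ is the asymptotic shape [13].

For most $F$, the variance of $T(0,nu)$ is expected to have order $n^{2/3}$. The general upper bound is $Cn/\log n$ [4, 8]. Power savings were obtained recently for rotationally invariant models [1, 3], and for exponential weights the shape was shown to be strictly convex and differentiable [18]. Newman and Piza [17] proved the lower bound $c\log n$ in every direction, except for distributions which, after scaling, satisfy
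$$\inf\operatorname{supp}F=1,\qquad F(1)\ge\vec p_c. \tag{1.2}$$
Here $\vec p_c$ is the critical probability of oriented bond percolation.

To describe these distributions, give $u=(u_1,u_2)$ the coordinates
$$x=u_1-u_2,\qquad s=u_1+u_2,$$
and call $s$ the *level*. A path is *oriented* if every step raises the level. An edge is *open* if $t(e)=1$, and an *open path* is an oriented path of open edges. Let $r_n$ be the largest $x$ reached at level $n$ by an open path from $\{x\le0,\ s=0\}$. Under (1.2), $r_n/n$ converges to a constant $\alpha$, which is zero exactly when $F(1)=\vec p_c$ [11].

The set $\{|x|\le\alpha s\}$ is the *percolation cone*. In the first quadrant, $\mu(u)=|u|_1$ holds precisely on this cone [12, 16]. The variance is bounded in directions interior to it [17]. Zhang [22] proved that the variance is at least $c\log n$ along the axis, so the size of the fluctuations depends on the direction. Auffinger and Damron [2] extended this bound to all directions outside the cone.

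The boundary of the cone remains. Remark 7 of [22] states without proof that the variance is bounded there too. We show that this is true when $F(1)>\vec p_c$. When $F(1)=\vec p_c$, the cone is a single ray and the statement can fail. There we find a third regime, under the assumption
$$\inf\operatorname{supp}F=1,\qquad F(1)=F(1+\delta)=\vec p_c\quad\text{for some }\delta\in(0,1]. \tag{1.3}$$

The geometry of this regime is that of critical oriented percolation. Duminil-Copin, Tassion and Teixeira [10] found widths $W_n$ such that crossing probabilities of $W_n\times n$ rectangles stay away from $0$ and $1$ (Lemma 1 below). They proved $cn^{2/5}\le W_n\le n^{1-c}$. Our first theorem shows that the width is strictly superdiffusive. The idea is that edges at distance about $W_\ell$ behind the right edge contribute at least $c(n/\ell)W_\ell^2$ to the variance of $r_n$, and that well separated scales $\ell$ contribute orthogonally.

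Below, $c$ and $C$ are positive constants that may depend on $F$ and may change from line to line.

**Theorem 1.** *For critical oriented percolation there is $\varepsilon>0$ such that, for all large $n$,*
$$W_n\ge cn^{1/2+\varepsilon}\qquad\text{and}\qquad \operatorname{Var}(r_n)\ge cn^{1+2\varepsilon}.$$

**Corollary 1.** *Assume (1.1) and (1.3). There is $\varepsilon>0$ such that, with probability tending to one, every optimal path from $(0,0)$ to $(n,n)$ has maximal distance from the diagonal between $n^{1/2+\varepsilon}$ and $n^{1-\varepsilon}$.*

**Corollary 2.** *Assume (1.1) and (1.2) with $F(1)=\vec p_c$. There is $\varepsilon>0$ such that, for all small $\varphi\neq0$,*
$$0<\mu(1+\varphi,1-\varphi)-2\le C|\varphi|^{2+\varepsilon}.$$

The strict inequality here is Marchand's [16]. Thus $(1/2,1/2)$ is an exposed point of $\mathbf B$ at which the curvature is zero.

**Theorem 2.** *Assume (1.1) and (1.3), and let $T_n=T((0,0),(n,n))$. For all large $n$,*
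$$c\log n\le ET_n-2n\le C\log n,\qquad c\log n\le \operatorname{Var}(T_n)\le C\log n.$$
*Moreover, $(T_n-ET_n)/\sqrt{\operatorname{Var}(T_n)}$ converges in distribution to a standard normal variable.*

**Theorem 3.** *Assume (1.1) and (1.2) with $F(1)>\vec p_c$, and let $A>0$. Then $T(0,v)-s$ has a uniformly bounded exponential moment over all vertices $v=(x,s)$ with $s\ge0$ and $|x|\le\alpha s+A$.*

**Remark 1.** Together with [2, 17], these theorems determine when the variance is bounded. Let $F(0)<p_c$ and $r=\inf\operatorname{supp}F$. If $r>0$ and $F(r)=\vec p_c$, assume that $r$ is isolated in the support. Then, for $u\neq0$ in the first quadrant, $\operatorname{Var}T(0,nu)$ is bounded if and only if $r>0$, $F(r)>\vec p_c$ and $u$ lies in the closed cone.

**Remark 2.** Under (1.3), the diagonal has fluctuation exponent $\chi=0$, while its wandering exponent $\xi$ lies strictly between $1/2$ and $1$. This does not conflict with Chatterjee's proof of $\chi=2\xi-1$ [6], which assumes that the exponents are the same in all directions.

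**Remark 3.** Theorem 2 parallels the theorem of Kesten and Zhang [14] for $F(0)=p_c$, where $\mu=0$; see also [7]. Their proof separates scales by circuits of zero passage time. Here there are no such circuits, and an optimal path can go around any given open crossing. We know of no earlier Gaussian limit for $T(0,nu)$ in the standard lattice model with $\mu>0$. The directed model on and near the cone is studied in [21], and a scaling limit on the boundary of its supercritical cone is conjectured in [19].

**Remark 4.** We do not prove the conjectured order $n^{2/3}$ outside the cone. Nor do we determine the diagonal variance when the critical atom is not isolated. By analogy with [9, 20], it should then depend on the behavior of $F$ just above $1$.

## 2. Preliminaries for the proof of Theorem 1

In Sections 2–5, edges are open with probability $\vec p_c$. We use the coordinates $(x,s)$, so the vertices are the integer points with $x+s$ even. Rectangles have integer corners. The *width* and *height* of a path are the lengths of its ranges in $x$ and $s$.

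A *vertical*, *rightward* or *leftward crossing* of a rectangle is an oriented path inside it joining the corresponding sides. By planarity, a path joining the left and right sides of a rectangle meets every path joining its bottom and top, provided both stay inside it. We use this repeatedly to glue crossings.

Let $\mathsf H(m,n)$ and $\mathsf V(m,n)$ be the probabilities of an open rightward and an open vertical crossing of $[0,m]\times[0,n]$. For even $n$, a leftward crossing also has probability $\mathsf H(m,n)$, by exchanging top and bottom.

**Lemma 1** ([10, Theorem 1.3]). *There are positive integers $W_n$ and a constant $c_1>0$ such that, for all large $n$,*
$$c_1\le \mathsf H(3W_n,n)\le \mathsf H(W_n,3n)\le1-c_1,\qquad c_1\le \mathsf V(W_n,3n)\le \mathsf V(3W_n,n)\le1-c_1 .$$

We need a more flexible version. Its proof follows the ideas of [10].

**Lemma 2.** *There are nondecreasing even integers $w_k$, comparable to $W_n$ for $2^k\le n\le2^{k+1}$, and constants $K,\beta>0$ with the following properties. Here $A\ge1$ is arbitrary and $k$ is large, depending on $A$.*

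*(a) $w_{k+1}\le Cw_k$ and $w_{k+K}\ge2w_k$.*

*(b) With probability at least $c(A)$, a given rectangle of width at most $Aw_k$ and height at most $A2^k$ contains no open path of width at least $w_k/A$ or of height at least $2^k/A$.*

*(c) $w_{k+j}\le C2^{(1-\beta)j}w_k$ for all $j\ge0$.*

*(d) A rectangle of width in $[w_k/A,Aw_k]$ and height in $[2^k/A,A2^k]$ has each of the three kinds of open crossing with probability at least $c(A)$.*

**Proof.** (a) If $N\le3n$, a rightward crossing of $[0,3W_N]\times[0,N]$ crosses $\lfloor3W_N/(W_n+1)\rfloor$ edge-disjoint translates of $[0,W_n]\times[0,3n]$. Lemma 1 therefore gives $W_N\le CW_n$.

If $W_N\le3W_n$, a vertical crossing of $[0,W_N]\times[0,3N]$ crosses $\lfloor3N/(n+1)\rfloor$ edge-disjoint translates of $[0,3W_n]\times[0,n]$, so $N\le Cn$. We may thus take $w_k=2\max_{k_*\le j\le k}W_{2^j}$ for a large fixed $k_*$.

(b) Choose $m=2^{k-i}$, with $i=i(A)$, so that $2m\le2^k/A$ and $2W_m\le w_k/A$. Take a grid with vertical mesh $m$ and an even horizontal mesh between $W_m/2$ and $W_m$.

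A path of height at most $2m$ and width at least $2W_m$ crosses a grid translate of $[0,W_m]\times[0,3m]$ horizontally. A path of height $2m$ and width less than $2W_m$ crosses a grid translate of $[0,3W_m]\times[0,m]$ vertically. Every path to be excluded contains a subpath of one of these types. Boundedly many translates meet the rectangle, so Lemma 1 and Harris' inequality give (b).

Splitting a rectangle into independent strips, we deduce that for $j\ge1$,
$$P\big(\text{a given } jw_k\times2^{k+1}\text{ rectangle has an open horizontal crossing}\big)\le(1-c)^j. \tag{2.1}$$
Also, if $r_n<-jw_k$, none of the $j$ strips of width $w_k$ tiling $[-jw_k,0]\times[0,n]$ has an open vertical crossing. Hence
$$P(|r_n|>jw_k)\le2(1-c)^j\qquad(n\le2^{k+1}). \tag{2.2}$$

(c) Let $2^k\le n\le2^{k+1}$ and $W=W_n$. Open vertical crossings of $[0,W]\times[0,n]$ and $[2W,3W]\times[0,n]$, with an open rightward crossing of $[0,3W]\times[0,n]$, join $\{x\le W,\ s=0\}$ to $\{x\ge2W,\ s=n\}$. On the other hand, if $[-2w_k,w_k]\times[0,n]$ contains no open path of width $w_k$ or height $n$, then $r_n<-w_k$. Therefore
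$$P(r_n\ge W_n)\ge c,\qquad P(r_n<-w_k)\ge c. \tag{2.3}$$

Now take $n=2^k$ and $\rho_k=Er_n^+$. By (2.2) and (2.3), $\rho_k$ is comparable to $w_k$. Restarting from a full half-line at level $n$ gives $r_{2n}\le r_n+r_n'$, where $r_n'$ is an independent copy of $r_n$. Since $(a+b)^+\le a^++b^+-\min(a^+,b^-)$, we obtain
$$\rho_{k+1}\le2\rho_k-cw_k\le2^{1-\beta}\rho_k.$$

(d) Let $m$ be even and $W=W_m$. Take rightward crossings of the first rectangles below, and vertical crossings of the second:
$$[2iW,(2i+3)W]\times[im,(i+1)m],\qquad [2iW,(2i+1)W]\times[(i-1)m,(i+1)m]. \tag{2.4}$$
For $0\le i<J$, these glue into an oriented path that advances by at least $2JW$ within $Jm$ levels. By (c), we can choose $m=2^{k-i(A)}$ and $J=J(A)$ so that a translate of this path crosses the given rectangle. Leftward crossings are symmetric.

For a vertical crossing, alternate rightward and leftward crossings of $[0,3W]\times[im,(i+1)m]$. Link them by vertical crossings of height $2m$ in the columns $[2W,3W]$ and $[0,W]$. Harris' inequality completes the proof. $\square$

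## 3. Proof of Theorem 1

Let $\xi_s$ be the set reached at level $s$ from $\{x\le0,\ s=0\}$, so that $r_s=\max\xi_s$. Let $\mathcal F_s$ be generated by the edges below level $s$, and put $e_s=Er_s$.

For a set $B$ on an even level, let $R_m(B)$ be the largest $x$ reached from $B$ at $m$ levels higher, and let $V_m(B)=ER_m(B)$. For even $b$, write $H_b$ for the half-line $\{x\le b\}$ on that level. Then $V_m(H_b)=b+e_m$.

We use the additivity argument of Durrett [11]. If $B\subset H_b$ is infinite and $B'\supset B\cup S$, then
$$R_m(B')-R_m(B)\ge\big(R_m(S)-R_m(H_b)\big)^+=R_m(H_b\cup S)-R_m(H_b). \tag{3.1}$$

Fix $n=2^k$ and $j_0\le j<k$, where $j_0$ is a large constant. Put $\ell=2^j$ and $w=w_j$. We construct a random variable $N_{j,h}$ for each $h\in\{0,2\ell,\dots,n-2\ell\}$. Write $m=n-h-2\ell$.

**Step 1. Good levels.** Call $h$ *good* if
$$E(r_{h+\ell}-r_h)^-\le C_0w,\qquad d(m):=e_{2\ell}+e_m-e_{m+2\ell}\le C_0w. \tag{3.2}$$
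We claim that at least half of the levels $h$ are good if $C_0$ is large.

Each increment $r_{h+\ell}-r_h$ is at most a copy of $r_\ell$, so its positive part has mean at most $Cw$. By (2.2) and Lemma 2(c), $|e_n|\le C(n/\ell)w$. Hence the sum of $E(r_{h+\ell}-r_h)^-$ over all multiples $h<n$ of $\ell$ is at most $C(n/\ell)w$.

The numbers $d(m)$ are nonnegative by subadditivity, and their sum is
$$(n/2\ell)e_{2\ell}-e_n\le C(n/\ell)w.$$
Markov's inequality proves the claim.

**Step 2. The variables $N_{j,h}$.** Let $L\ge2$ be a large fixed integer. In Steps 2 and 3, horizontal positions are measured from $r_h$ in units of $w$. Put
$$\mathcal Z=[-12L,-3L]\times[h,h+\ell].$$
Let $D$ be the event that $\mathcal Z$ contains no open path of width one unit or of height $\ell$. By Lemma 2(b), $q=P(D\mid\mathcal F_h)$ is deterministic and at least $c(L)$.

Let $\tau$ be the first level in $[h,h+\ell]$ at which the right edge is strictly to the left of $-2L$. If there is none, let $\tau=h+\ell$. Define
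$$N_{j,h}=q-P(D\mid\mathcal F_\tau).$$
Then $EN_{j,h}=0$ and $|N_{j,h}|\le1$.

Let $Q$ have density $P(D\mid\mathcal F_\tau)/q$ with respect to $P$. Under $Q$, given $\mathcal F_s$ with $h\le s<\tau$, the edges between levels $s$ and $s+1$ have a density which is a decreasing function of the edges in $\mathcal Z$. By Harris' inequality, their law is stochastically smaller than the product law. All other rows have the product law.

We can therefore construct, row by row, configurations $\omega$ and $\omega'$ with laws $P$ and $Q$ such that $\omega'\le\omega$ and the two agree outside $\mathcal Z$. If $\tau(\omega')=h+\ell$, then $\omega'\in D$ almost surely. Moreover,
$$E[r_nN_{j,h}]=q\,E[r_n(\omega)-r_n(\omega')], \tag{3.3}$$
and the difference on the right is nonnegative.

**Step 3. The effect of a good level.** We show that
$$E[r_nN_{j,h}]\ge cw\qquad\text{if $h$ is good}. \tag{3.4}$$
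Let $M=[-11L,-4L]\times[h,h+2\ell]$, and let $S$ be the set of top endpoints of open vertical crossings of $M$ in $\omega$. Consider the following events for $\omega$.

1. An open path joins $\xi_h$ to level $h+\ell$ inside $[-2L,2L]$.
2. There is an open leftward crossing of $[-11L,2L]\times[h,h+\ell]$.
3. $V_m(H_{-10L}\cup S)\ge V_m(H_{-10L})+3Lw$.
4. Neither $[2L,2L+1]\times[h,h+\ell]$ nor $[-11L-1,-11L]\times[h+\ell,h+2\ell]$ has an open horizontal crossing.
5. The rectangle $[-4L,2L+2]\times[h+\ell,h+2\ell]$ contains no open path of width one unit or of height $\ell$.

Event 1 has probability at least $1/2$ if $L$ is large. Indeed, by (3.2), the right edge at level $h+\ell$ is to the left of $-L$ with probability at most $C_0/L$. Otherwise, a path leading to it can leave $[-2L,2L]$ only by crossing $[0,2L]$ or $[-2L,-L]$, and (2.1) applies.

Given $\mathcal F_h$, event 3 also has probability at least $1/2$. To see this, start from $H_{-5L}$ at level $h$, and let $\zeta$ be the set reached at level $h+2\ell$. The variable $V_m(H_{\max\zeta})-V_m(\zeta)$ is nonnegative and has mean $d(m)\le C_0w$. Together with (2.2), this gives
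$$V_m(\zeta)\ge V_m(H_{-7L})$$
with probability close to one when $L$ is large. By (2.1), also with probability close to one, neither $[-5L,-4L]$ nor $[-11L,-10L]$ has an open horizontal crossing between levels $h$ and $h+2\ell$. In that case $\zeta\subset H_{-10L}\cup S$, and event 3 follows.

Now fix $L$. Given $\mathcal F_h$, events 1–3 are increasing. Events 4 and 5 are decreasing, and they use none of the edges used by events 1–3. By Lemma 2 and Harris' inequality, all five occur with probability at least $c$.

Suppose that they do. The crossing in event 2 first meets the path in event 1, and then meets every vertical crossing of $M$. Hence $\xi_{h+2\ell}(\omega)\supset S$.

The path in event 1 avoids $\mathcal Z$, so it is open in $\omega'$. Thus $\tau(\omega')=h+\ell$ and $\omega'\in D$. Together with event 4, this gives
$$\xi_{h+\ell}(\omega')\subset(-\infty,-12L+1]\cup[-3L-1,2L+1].$$
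By event 4, the descendants of the first interval do not reach $-11L$ by level $h+2\ell$. By event 5, the second interval has no descendants at that level. Therefore $\xi_{h+2\ell}(\omega')\subset H_{-10L}$.

Above level $h+2\ell$, the two configurations agree and are independent of the past. By (3.1) and event 3, the conditional mean of $r_n(\omega)-r_n(\omega')$ is at least $3Lw$. Now (3.3) gives (3.4).

**Step 4. Orthogonality.** Choose $K'$ so that $w_{j+K'}\ge12w_j$ for all large $j$, and restrict $j$ to multiples of $K'$. We claim that the variables $N_{j,h}$ are then pairwise orthogonal.

Each is the final value of a martingale in the filtration $(\mathcal F_s)$. Its increment from $s$ to $s+1$ vanishes unless $h\le s<\tau$. Given $\mathcal F_s$, this increment depends only on the edges of $\mathcal Z$ in that row.

For equal $j$, the martingales run during disjoint intervals. Suppose that the martingales for $(j,h)$ and $(j',h')$, with $j'<j$, are both running at level $s$. Since $h$ is a multiple of $2^{j'+1}$, we have $h\le h'\le s$. Thus $r_{h'}\ge r_h-2Lw_j$, and the rectangle $\mathcal Z$ for $(j',h')$ lies in
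$$x\ge r_{h'}-12Lw_{j'}\ge r_h-3Lw_j.$$
It shares no edge with the rectangle for $(j,h)$. The two increments are therefore conditionally independent with mean zero, which proves the claim.

By (2.2), Bessel's inequality, Step 1 and (3.4),
$$Cw_k^2\ge\operatorname{Var}(r_n)\ge\sum_{j,h}\big(E[r_nN_{j,h}]\big)^2\ge c\sum_{\substack{j_0\le j<k\\ K'\mid j}}2^{k-j}w_j^2 .$$
Thus $u_k=w_k^2/2^k$ is at least a constant times the sum of the preceding $u_j$ with $K'\mid j$. Each new term multiplies this sum by at least $1+c$. Consequently $u_k\ge c2^{2\varepsilon k}$ for some $\varepsilon>0$. This is the bound on $W_n$, and the variance bound follows from (2.3). $\square$

## 4. Corollaries of Theorem 1

A step along $e$ has *cost* $t(e)-1$ if it raises the level, and $t(e)+1$ if it lowers it. The cost of a path is its passage time minus its gain in level. Thus
$$X_n:=T_n-2n$$
is the least cost from the origin to the point $(x,s)=(0,2n)$.

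Costs are nonnegative, and a downward step costs at least $2$. Under (1.3), a path either is open or contains a step of cost at least $\delta$. Reflecting in a level and reversing paths preserves costs and their law.

**Lemma 3.** *Suppose that, with probability at least $c$, an open path joins two given vertex sets within a given finite edge set. Among the oriented paths doing so, choose one with the fewest closed edges, using only the open or closed states of these edges. Its cost $\kappa$ satisfies $Ee^{\theta\kappa}\le2$ for some $\theta=\theta(c,F)>0$.*

**Proof.** Let $N$ be its number of closed edges. Let $S_i$ be the set of vertices reachable from the source with at most $i$ closed edges. For $i<N$, the oriented edges leaving $S_i$ are closed and block every open connection. These edge sets are disjoint, since the $i$th leads from distance exactly $i$ to distance exactly $i+1$.

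The van den Berg–Kesten inequality [5] gives $P(N\ge j)\le(1-c)^j$. Given the states of the edges, $\kappa$ is a sum of $N$ independent variables with the law of $t(e)-1$ conditioned to be positive. Now apply (1.1). $\square$

We call a crossing chosen in this way *cheap*.

Fix an even integer $\Lambda\ge2$, and let $k_0$ be large, depending on $\Lambda$. A *transit of scale $l$* is a path, not necessarily oriented, from level $2^l$ to level $2^{l+1}$ which stays between these levels. It is *central* if it lies in $|x|\le\Lambda w_l$. Put $I_l=\{|x|\le w_l,\ s=2^l\}$.

For $l\ge k_0$, let $Z_l$ be the total cost of the following three cheap crossings:

- a rightward crossing of $[-\Lambda w_l,(\Lambda+1)w_l]\times[2^l,3\cdot2^{l-1}]$;
- a vertical crossing of $[\Lambda w_l,(\Lambda+1)w_l]\times[2^l,2^{l+1}]$;
- a leftward crossing of $[-\Lambda w_l,(\Lambda+1)w_l]\times[3\cdot2^{l-1},2^{l+1}]$.

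Let $Z_l^1$ be the same quantity with $\Lambda$ replaced by $1$. Let $v_l$ be a cheap vertical crossing of $[-w_l,w_l]\times[2^l,2^{l+2}]$. Set
$$z_l=\operatorname{cost}(v_l)+Z_l^1,\qquad \Theta(i,j)=Z_i+Z_j+\sum_{l=i}^jz_l.$$
By Lemmas 2 and 3, $Z_l$ and $z_l$ have uniformly bounded exponential moments. The bound for $z_l$ does not depend on $\Lambda$, and $z_l$ depends only on levels between $2^l$ and $2^{l+2}$. In particular,
$$\|\Theta(i,j)\|_p\le C_p(j-i+1)\qquad(p\ge1). \tag{4.1}$$

**Lemma 4.** *Let $k_0\le i\le j$, and let $\gamma,\gamma'$ be central transits of scales $i,j$. There is an oriented path from a vertex of $\gamma$ to a vertex of $\gamma'$ of cost at most $\Theta(i,j)$.*

*We may replace $\gamma$ by $I_i$ and drop the first term of $\Theta(i,j)$. We may also replace $\gamma'$ by level $2^j$. If we do both, the path lies in $|x|\le2w_j$.*

**Proof.** The three crossings defining $Z_l$ glue into an oriented path. It meets every central transit of scale $l$ on its rightward leg, and again on its leftward leg. So it allows us to switch from any central transit to any other at cost at most $Z_l$.

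For $i=j$, one switch suffices. For $i<j$, switch from $\gamma$ to $v_i$. For $i<l<j$, switch from $v_{l-1}$ to $v_l$ using the crossings defining $Z_l^1$. Finally, switch from $v_{j-1}$ to $\gamma'$. The variants follow by omitting the first or last switch. $\square$

The origin can be joined to any point of $I_{k_0}$ within a fixed finite box. Hence, for $j\ge k_0$,
$$\text{the origin is joined to level $2^j$ by an oriented path in $|x|\le2w_j$ whose cost has $L^p$ norm at most }C_pj. \tag{4.2}$$

Next let $2^{j+1}\le n<2^{j+2}$, and take a cheap vertical crossing of $[-w_j,w_j]\times[2^j,2n-2^j]$. Lemma 4 joins the origin to its lower half. The reflected construction joins its upper half to $(0,2n)$. Thus
$$\|X_n\|_p\le C_p\log n. \tag{4.3}$$

**Proof of Corollary 1.** By (4.3), $X_n\le(\log n)^2$ with probability tending to one. On this event, optimal paths stay between levels $-n$ and $3n$.

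Let $2^k\le n<2^{k+1}$ and $J=\lceil(\log n)^3\rceil$. On each side of $x=0$, take the first $J$ strips of width $w_k$ between these levels. By Lemma 2(b) and independence, at least $cJ$ strips on each side have no open horizontal crossing, with probability tending to one. A path reaching $|x|=Jw_k$ then costs at least $c\delta J$, so it is not optimal.

Now let $2^j\le n/(\log n)^3<2^{j+1}$. Consider the rectangles
$$[-w_j,w_j]\times[i2^j,(i+1)2^j],\qquad 0\le i<n/2^j.$$
With probability tending to one, at least $c(\log n)^3$ of them have no open vertical crossing. So no optimal path stays in $|x|\le w_j$.

The maximum of $|x|$ along an optimal path therefore lies between $w_j$ and $Jw_k$. Theorem 1 and Lemma 2(c) finish the proof. $\square$

**Proof of Corollary 2.** The function $g(\varphi)=\mu(1+\varphi,1-\varphi)-2$ is even and convex, and $g(0)=0$ by (4.3).

Take cheap crossings of the rectangles (2.4), with $m=2^k$ and with $W$ replaced by $w_k$. They give a path of mean cost at most $CJ$ whose endpoints are within bounded distance, depending on $k$, of $(0,0)$ and $(2Jw_k,J2^k)$. Letting $J\to\infty$, we obtain
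$$g(2w_k/2^k)\le C2^{-k}.$$
By Theorem 1, $2w_k/2^k\ge c2^{-(1/2-\varepsilon)k}$. Since $g$ is nondecreasing on $[0,\infty)$, it follows that $g(\varphi)\le C|\varphi|^{2/(1-2\varepsilon)}$ for small $\varphi$. Positivity is Theorem 1.3 of [16]. $\square$

## 5. Proof of Theorem 2

For $k_0<a<b$, let $Y(a,b)$ be the least cost of a path from $I_a$ to level $2^b$ which stays between levels $2^a$ and $2^b$. These variables are independent over intervals with disjoint interiors. Lemma 4 and (4.1) give
$$\|Y(a,b)\|_p\le C_p(b-a). \tag{5.1}$$

A minimizer exists because a bound on the cost bounds the length. Choose one, $\Gamma$, by a fixed rule, so that it is self-avoiding and meets level $2^b$ only at its end.

For $a\le l<b$, let $\Gamma_l$ be the transit of scale $l$ in $\Gamma$ which ends at the first visit to level $2^{l+1}$ and starts at the last preceding visit to level $2^l$. Call $l$ *central* if $\Gamma_l$ is central. We also declare $a-1$ and $b$ central, taking $\Gamma_{a-1}$ and $\Gamma_b$ to be the first and last vertices of $\Gamma$.

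For central $i<j$, let $\Gamma[i,j]$ be the part of $\Gamma$ between the end of $\Gamma_i$ and the start of $\Gamma_j$. Lemma 4 provides a path that can replace a part of $\Gamma$ containing $\Gamma[i,j]$. By minimality,
$$\operatorname{cost}(\Gamma[i,j])\le\Theta(i,j). \tag{5.2}$$

**Lemma 5.** *If $\Lambda$ is large, then, uniformly in $a,b,i,j$,*
$$P(i\text{ and }j\text{ are consecutive central indices})\le Ce^{-c(j-i)}.$$

**Proof.** We may assume $j-i\ge2K$. Consider the indices $l=i+K,i+2K,\dots$ below $j$. There are at least $(j-i)/2K$ of them.

Tile each of the two rectangles $\{\Lambda w_l/2\le\pm x\le\Lambda w_l,\ 0\le s\le2^{l+1}\}$ by $\Lambda/2$ strips of width $w_l$. Count the strips on each side with no open horizontal crossing, and let $B_l$ be the smaller count. By Lemma 2(a), different $l$ use disjoint edges. By Lemma 2(b),
$$Ee^{-B_l}\le2(1-c)^{\Lambda/2},$$
where $c$ does not depend on $\Lambda$.

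Suppose that $i$ and $j$ are consecutive central indices. For each of these $l$, the path $\Gamma[i,j]$ starts in $|x|\le\Lambda w_l/2$ and reaches $|x|>\Lambda w_l$ without rising above level $2^{l+1}$. It therefore crosses all the strips on one side. By (5.2),
$$\delta\sum_lB_l\le\Theta(i,j).$$

The $z_l$ have dependence range one. So there is $C_1$, independent of $\Lambda$, such that $\sum_{l=i}^jz_l\le C_1(j-i)$ except with probability $e^{-(j-i)}$. Choose $\Lambda$ so large that the exponential Chebyshev inequality gives
$$P\Big(\delta\sum_lB_l\le(C_1+1)(j-i)\Big)\le e^{-(j-i)}.$$
For this fixed $\Lambda$, we also have $P(Z_i+Z_j>j-i)\le Ce^{-c(j-i)}$. These three estimates prove the lemma. $\square$

Fix this $\Lambda$. Let $k^-$ and $k^+$ be the nearest central indices strictly below and strictly above $k$. By Lemma 5, $k-k^-$ and $k^+-k$ have uniform exponential tails.

We will use the following consequence of (4.1) and the Cauchy–Schwarz inequality. If $i\le j$ are random indices whose distances from a fixed index have uniform exponential tails, then
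$$\|\Theta(i,j)\|_2\le C. \tag{5.3}$$

**Lemma 6.** *For $k_0<a<m<b$,*
$$\|Y(a,b)-Y(a,m)-Y(m,b)\|_2\le C.$$

**Proof.** Let $i$ be the last central index below $m$ for the minimizer of $Y(a,m)$. Let $j$ be the first central index at least $m$ for the minimizer of $Y(m,b)$. Joining these paths by Lemma 4 gives
$$Y(a,b)\le Y(a,m)+Y(m,b)+\Theta(i,j),$$
and (5.3) bounds the error.

For the other direction, let $\Gamma$ minimize $Y(a,b)$. Let $k\ge m$ be the largest index such that $\Gamma$ visits level $2^m$ at or after its first visit to level $2^k$. Then $k<b$; put $j=k^+$.

From the start of $\Gamma_j$ onward, $\Gamma$ stays above level $2^m$, and Lemma 4 joins $I_m$ to $\Gamma_j$. The part of $\Gamma$ up to its first visit to level $2^m$ costs at least $Y(a,m)$. Hence
$$Y(a,m)+Y(m,b)\le Y(a,b)+\Theta(m,j).$$

It remains to bound the tail of $j-m$. If $k=l>m$, then $\Gamma[l^-,l^+]$ descends from level $2^l$ to level $2^m$, at cost at least $2^l$. By (5.2) and (5.3), $P(k=l)\le C2^{-l}$. Together with Lemma 5, this shows that $j-m$ has a uniform exponential tail. Now apply (5.3). $\square$

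**Lemma 7.** *If $b-a$ is large, then $EY(a,b)\ge c(b-a)$ and $\operatorname{Var}Y(a,b)\ge c(b-a)$.*

**Proof.** By Lemma 5, we can choose $M_1$ so that any given $M_1$ consecutive indices in $[a,b)$ contain a central one with probability at least $0.9$.

Next choose $M>M_1$ so that, for all $k>k_0$, the probability of an open path from
$$\{|x|\le\Lambda w_{k+M_1},\ 0\le s\le2^{k+M_1}\}$$
to level $2^{k+M}$ is at most $0.1$. To see that this is possible, consider the regions
$$\big([-2w_l,2w_l]\times[0,2^{l+1}]\big)\setminus\big([-w_l,w_l]\times[0,2^l]\big),\qquad K\mid l.$$
They are disjoint, and by Lemma 2(b) each stops all open paths with probability at least $c$. The number of them that the path must pass tends to infinity with $M$, uniformly in $k$.

Let $a\le k\le b-M-M_1$. With probability at least $0.7$, there are central indices $i\in[k,k+M_1)$ and $j\in[k+M,k+M+M_1)$ such that $\operatorname{cost}(\Gamma[i,j])\ge\delta$. Taking values of $k$ spaced $M+M_1+1$ apart gives disjoint parts of $\Gamma$, and proves the bound on the mean.

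Let $A_k$ be the event that $Z_l=z_l=0$ for $k\le l<k+M+M_1$. It says that boundedly many rectangles have open crossings, so $P(A_k)\ge c$. By Harris' inequality, we can couple the weights $t$ with weights $t'\le t$ having law $P(\,\cdot\mid A_k)$.

Suppose that the event in the preceding paragraph holds for $t$. Under $t'$, Lemma 4 joins $\Gamma_i$ to $\Gamma_j$ at no cost, and no step of $\Gamma$ costs more than before. Therefore
$$E[Y(a,b)\mid A_k]\le EY(a,b)-0.7\delta.$$
For values of $k$ spaced as above, the events $A_k$ are independent. As in the method of Newman and Piza [17], Bessel's inequality now gives
$$\operatorname{Var}Y(a,b)\ge\sum_k\frac{\operatorname{Cov}(Y(a,b),\mathbf 1_{A_k})^2}{\operatorname{Var}\mathbf 1_{A_k}}\ge\sum_k(0.7\delta)^2P(A_k)\ge c(b-a).\qquad\square$$

**Lemma 8.** *We have $\operatorname{Var}Y(a,b)\le C(b-a)$. As $b-a\to\infty$, the standardized variable $Y(a,b)$ converges to a standard normal variable, uniformly in $a$.*

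**Proof.** For a partition $a=a_0<\dots<a_N=b$, we claim that
$$\operatorname{Var}\Big(Y(a,b)-\sum_{i=1}^NY(a_{i-1},a_i)\Big)\le CN. \tag{5.4}$$
Let $f_d$ be the supremum of the corresponding standard deviation over all partitions with $N\le2^d$. Split a partition in the middle. The remainders for its two halves are independent, so Lemma 6 gives $f_d\le C+\sqrt2f_{d-1}$. Since $f_0=0$, (5.4) follows.

Blocks of length one, together with (5.1), give the variance bound.

For the limit theorem, put $n_0=b-a$ and use blocks of length between $M$ and $2M$, where $M=\lfloor n_0^{1/10}\rfloor$. The block variables are independent. By Lemma 7, their sum has variance at least $cn_0$. By (5.1), their fourth central moments sum to at most $Cn_0M^3=o(n_0^2)$. Lyapunov's theorem therefore applies to their sum. By (5.4), the remainder has variance $o(n_0)$. $\square$

**Completion of the proof.** Let $a>k_0$ be the least integer with $w_a\ge(\log n)^2$, so that $a=O(\log\log n)$. Translate the endpoints defining $X_n$ to $(0,2^a)$ and $(0,2^a+2n)$. Put $m=2^a+n$, and choose $b$ with $2^{b+1}\le m<2^{b+2}$.

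Let $Y=Y(a,b)$, and let $Y'$ be the corresponding variable after reflection in level $m$. These are independent and identically distributed. We show that
$$\|X_n-Y-Y'\|_2\le C\log\log n. \tag{5.5}$$

Suppose first that $X_n\le(\log n)^2$. Up to its last visit to level $2^a$, an optimal path takes equally many upward and downward steps, so it takes at most $X_n$ steps. This last visit therefore lies in $I_a$. The part of the path from there to level $2^b$ costs at least $Y$. A disjoint part near the other end costs at least $Y'$. Thus, by (4.3) and (5.1),
$$\|(Y+Y'-X_n)^+\|_2\le\|Y+Y'\|_4\,P\big(X_n>(\log n)^2\big)^{1/4}\le C.$$

For the reverse bound, a translate of (4.2) gives a central transit $\gamma_0$ of scale $a$ starting at $(0,2^a)$. Its cost has $L^2$ norm at most $Ca$. Let $v_*$ be a cheap vertical crossing of $[-w_b,w_b]\times[2^b,2m-2^b]$. For the minimizer $\Gamma$ of $Y$, put $j=(a-1)^+$ and $i=b^-$.

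If $j<i$, use Lemma 4 to go from $\gamma_0$ to $\Gamma_j$, follow $\Gamma$ to $\Gamma_i$, and use Lemma 4 again to reach $v_*$. If $j\ge i$, use Lemma 4 to go directly from $\gamma_0$ to $v_*$. In either case we reach $v_*$ at a level at most $m$, at cost at most
$$\operatorname{cost}(\gamma_0)+\Theta(a,j)+Y+\Theta(i,b).$$
Follow $v_*$, and finish with the reflected construction. By (5.3), this proves (5.5).

Finally, $b-a$ is comparable to $\log n$. By (5.1) and Lemmas 7 and 8, $Y+Y'$ has mean and variance of order $\log n$ and is asymptotically normal. The error in (5.5) is $o(\sqrt{\log n})$, so the same conclusions hold for $X_n=T_n-2n$. $\square$

## 6. Proof of Theorem 3

Now let $\vec p_c<F(1)<1$. Kuczek [15] proved that, conditioned on an infinite open path from the origin, $(r_s-\alpha s)/\sqrt s$ converges to a centered normal variable with positive variance. Hence $P(r_s\ge\alpha s+A)\ge c$ for all large $s$.

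Let $v=(x,s)$ with $|x|\le\alpha s+A$ and $s$ large. Each of the following increasing events has probability at least $c$:

- an open path joins the origin to level $s$;
- an open path joins level $0$ to $v$;
- an open path joins $\{x'\le0\}$ on level $0$ to $\{x'\ge x\}$ on level $s$;
- an open path joins $\{x'\ge0\}$ on level $0$ to $\{x'\le x\}$ on level $s$.

By Harris' inequality, all four occur with probability at least $c^4$. By planarity, the first, third and fourth events give open paths from the origin to points weakly on both sides of $v$. The path in the second event must meet one of them. So the origin is joined to $v$ by an open path with probability at least $c^4$.

Lemma 3 does not use criticality. It gives $Ee^{\theta(T(0,v)-s)}\le2$, with $\theta>0$ independent of $v$. Only finitely many vertices remain, and (1.1) covers them. $\square$
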